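# Commuting transcendental meromorphic functions have the same Julia set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two commuting transcendental meromorphic functions have the same Julia set. For entire functions this answers a question of Baker. For functions with poles it removes the exceptional case in a theorem of Ferreira. The main step is an absolute bound on the number of linearly independent, rapidly growing solutions of $g\circ a_1=\dots=g\circ a_k$.

## 1. Introduction

Write $\mathcal F(f)$ and $J(f)$ for the Fatou and Julia sets of $f$, and $f^n$ for its iterates. Let $M(r,f)$ be the maximum modulus and $D_r=\{|z|<r\}$. Following [OS], two meromorphic functions *commute* if, at each point, $f\circ g$ and $g\circ f$ are equal or both undefined. They then have the same poles.

### Known results

Fatou and Julia proved that commuting rational maps of degree at least two have the same Julia set. Baker [B2] asked whether this holds for entire functions. The best general results for commuting transcendental $f,g$ are the following.

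* **Entire functions.** Bergweiler and Hinkkanen [BH] proved $J(f)=J(g)$ when neither function has a fast escaping Fatou component. Benini, Rippon and Stallard [BRS] proved it when neither has a simply connected fast escaping wandering domain. See [Ku] for a recent survey.
* **Functions with poles.** Let $\mathcal P$ be the class of functions with a single pole which is also an omitted value. Tsantaris [T] proved $J(f)=J(g)$ outside $\mathcal P$. Ferreira [F] proved it in $\mathcal P$ when there are no simply connected fast escaping wandering domains.

### New results

We remove both exceptions.

**Theorem 1.** *If $f$ and $g$ are commuting transcendental meromorphic functions, entire or not, then $J(f)=J(g)$. The same holds for commuting non-rational holomorphic self-maps of $\mathbb C^*$.*

This follows from a theorem on semiconjugacies.

**Theorem 2.** *Let $f,h$ be transcendental entire functions and $g$ a nonconstant entire function with $g\circ f=h\circ g$. Put $\mu(r)=M(r,f)$, and suppose that some iterate $\mu^l$ satisfies*
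$$M(r,g)\le \mu^l(r)\quad\text{for all large } r. \tag{1.1}$$

*(a) There is $n$ such that, for every $q\in\mathbb C$, the germs $f^n\circ\sigma$ span a finite-dimensional space, where $\sigma$ runs over the holomorphic germs at $q$ with $g\circ\sigma=\mathrm{id}$.*

*(b) $g(\mathcal F(f))\subset\mathcal F(h)$.*

The analytic core of the proof involves no dynamics.

**Theorem 3.** *There is an absolute constant $k_0$ with the following property. Let $g$ be a nonconstant entire function. Let $a_1,\dots,a_k$ be linearly independent holomorphic functions on $D_1$ such that*
$$g\circ a_1=\dots=g\circ a_k,\qquad \limsup_{|z|\to1}\,(1-|z|)^3\log|a_1(z)|=\infty .$$
*Then $k\le k_0$.*

Sections 2–4 prove Theorem 3. Near a suitable point, the span of the $a_j$ rescales to the solution space of a differential equation with constant coefficients. An energy estimate shows that this equation has only $o(k)$ independent $2\pi i$-periodic solutions. The rigidity of local symmetries of $g$ forces it to have at least $ck$. Sections 5–7 deduce Theorems 2 and 1.

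The use of subharmonic limits on well-chosen discs follows Eremenko and Sodin [ES], and the use of Wronskians goes back to Cartan. The continuation argument in Section 5 is a quantitative form of the length–area proof of Gross's star theorem.

## 2. Symmetries close to the identity

Let $G$ be a nonconstant entire function. Let $\mathcal S(r,\varepsilon)$ be the set of holomorphic maps $\kappa:D_r\to\mathbb C$ with $G\circ\kappa=G$ and $|\kappa-\mathrm{id}|\le r\varepsilon$. No constant in this section depends on $G$.

**Lemma 4.** *There are absolute constants $\gamma,\varepsilon_0>0$ with the following property. For $\varepsilon<\varepsilon_0$ there is $\tau\in\mathcal S(r,\varepsilon)$ such that every $\kappa\in\mathcal S(r,\varepsilon)$ satisfies*
$$\kappa^n\circ\tau^m\in\mathcal S(r/8,\varepsilon^{1+\gamma})$$
*for some integers $n,m$ with $1\le n\le\varepsilon^{-1/2}$ and $|m|\le\varepsilon^{-1/2}$.*

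*Proof.* Rescale so that $r=1$. The displacement $X=\kappa-\mathrm{id}$ has $X'=O(\varepsilon)$ on $D_{3/4}$. So for $|n|\le\varepsilon^{-1/2}$ the iterate $\kappa^n$ is defined on $D_{2/3}$, preserves $G$, and satisfies
$$\kappa^n=\mathrm{id}+nX+O(n^2\varepsilon^2). \tag{2.1}$$

Fix $z\in D_{1/2}$, and let $z^*$ maximise $|G|$ on the circle of radius $\sqrt\varepsilon$ about $z$. By the maximum principle, neither of the points $\kappa^{\pm1}(z^*)$ lies inside this circle. By (2.1),
$$\operatorname{Re}\big(X(z^*)\overline{(z^*-z)}\big)=O(\varepsilon^2).$$
Thus $X(z^*)$ is tangent to the circle up to an error $O(\varepsilon^{3/2})$. The point $z^*$ does not depend on $\kappa$. Hence any two displacements $X,Y$ satisfy $\operatorname{Im}(X\overline Y)=O(\varepsilon^{5/2})$ at $z^*$, and therefore also at $z$.

With $z=s+it$ and $\bar w=s-it$, the expression $X(z)\overline{Y(w)}-Y(z)\overline{X(w)}$ is holomorphic in $(s,t)\in D_{1/4}^2$. It is bounded by $2\varepsilon^2$, and it is $O(\varepsilon^{5/2})$ for real $s,t$. The two-constants theorem, applied in each variable, gives an absolute $\gamma\in(0,1/16]$ such that
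$$X(z)\overline{Y(w)}-Y(z)\overline{X(w)}=O(\varepsilon^{2+8\gamma}),\qquad z,w\in D_{1/8}. \tag{2.2}$$

Choose $\tau=\mathrm{id}+Y\in\mathcal S(1,\varepsilon)$ and $w\in D_{1/8}$ so that every displacement is bounded by $2|Y(w)|$ on $D_{1/8}$. We claim that every displacement satisfies
$$X=tY+O(\varepsilon^{1+4\gamma})\ \text{ on } D_{1/8},\quad\text{for some real } t \text{ with } |t|\le2.$$
If $|Y(w)|\le\varepsilon^{1+4\gamma}$, take $t=0$. Otherwise (2.2) gives the estimate with $t=\overline{X(w)/Y(w)}$. Evaluating at $w$ gives $(\operatorname{Im}t)\,Y(w)=O(\varepsilon^{1+4\gamma})$, so we may replace $t$ by its real part.

By Dirichlet's approximation theorem there are integers $1\le n\le\varepsilon^{-2\gamma}$ and $m$ with $|nt+m|\le\varepsilon^{2\gamma}$. Then $|m|\le 3n$, and on $D_{1/8}$,
$$\kappa^n\circ\tau^m-\mathrm{id}=nX+mY+O(n^2\varepsilon^2)=O(\varepsilon^{1+2\gamma}).\qquad\square$$

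**Lemma 5.** *For each integer $K\ge1$ there are $d,r,\eta_0>0$ with the following property. For $\eta<\eta_0$ there is a space of bounded holomorphic functions on $D_r$, of dimension at most $d$, which approximates every $\kappa-\mathrm{id}$ with $\kappa\in\mathcal S(1,\eta)$ uniformly to within $\eta^K$.*

*Proof.* Put $\eta_i=\eta^{(1+\gamma)^i}$ and $\mathcal S_i=\mathcal S(8^{-i},\eta_i)$. Let $\tau_i\in\mathcal S_i$ be given by Lemma 4. Fix $I$ with $(1+\gamma)^I\ge K+1$, and put $r=8^{-I}/2$.

Define operators $N_\kappa\phi=\phi\circ\kappa-\phi$. Write $N=O(\varepsilon)$ if, for any fixed radii $r\le r'<r''<2r$ and all small $\eta$,
$$\sup_{D_{r'}}|N\phi|\le C\varepsilon\sup_{D_{r''}}|\phi|,$$
where $C$ depends only on $K,r',r''$. Such bounds multiply under composition. We write $\equiv$ for equality up to $O(\eta^{K+1})$.

Let $\kappa\in\mathcal S_i$ with $i\le I$, and let $1\le|n|\le\eta_i^{-1/2}$. Cauchy's estimates give $N_\kappa=O(\eta_i)$ and $N_{\kappa^n}=O(\eta_i^{1/2})$. With $L=2K+2$ we have
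$$N_{\kappa^n}\equiv\sum_{j=1}^L\binom nj N_\kappa^j,\qquad N_\kappa\equiv\sum_{j=1}^L\binom{1/n}j N_{\kappa^n}^j. \tag{2.3}$$
The first relation is Newton's interpolation formula for the sequence $\nu\mapsto\phi\circ\kappa^\nu$. The $(L+1)$st difference of this sequence is $(N_\kappa^{L+1}\phi)\circ\kappa^\nu$, so the remainder is $O((|n|\eta_i)^{L+1})$. The second relation follows by substitution, since the two truncated binomial series compose to $x+\sum_{L<j\le L^2}O(|n|^j)x^j$.

We claim that for $\kappa\in\mathcal S_i$, the operator $N_\kappa$ is congruent to a noncommutative polynomial in $N_{\tau_0},\dots,N_{\tau_{I-1}}$ of degree bounded in terms of $K$. We use downward induction on $i$. For $i=I$ we have $N_\kappa\equiv0$. For $i<I$, take $\kappa'=\kappa^n\circ\tau_i^m\in\mathcal S_{i+1}$ from Lemma 4. Then
$$1+N_{\kappa^n}=(1+N_{\tau_i^{-m}})(1+N_{\kappa'}).$$
Apply the first relation in (2.3) to $\tau_i^{-m}$, the induction hypothesis to $\kappa'$, and then the second relation in (2.3). The errors remain $O(\eta^{K+1})$, because the operators being replaced are $O(1)$ and $|\binom{1/n}{j}|\le1$. This proves the claim.

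Finally, $\kappa-\mathrm{id}=N_\kappa\,\mathrm{id}$. So the required space is spanned by the images of $\mathrm{id}$ under the boundedly many monomials. $\square$

## 3. The local form of Theorem 3

For holomorphic functions $a_1,\dots,a_k$, let $W$ be their Wronskian and let $U=\log\max(1,|a_1|,\dots,|a_k|)$.

**Proposition 6.** *For every $c_0>0$ there is $k_0$ with the following property. Let $g$ be a nonconstant entire function. Suppose that for each $B$ in a sequence tending to infinity there are holomorphic functions $a_1,\dots,a_k$ on $D_9$ with $g\circ a_1=\dots=g\circ a_k$ and*
$$U\le B,\qquad \Delta U(D_1)\ge c_0B,\qquad \int_{D_9}\big|\log|W|\big|\le2kB. \tag{3.1}$$
*Then $k\le k_0$.*

*Proof.* Assume $k\ge2$. We suppress the dependence on $B$ and pass to subsequences freely. The constants $C,c,A$ depend only on $c_0$. The symbols $O$ and $o$ refer to $B\to\infty$, and may depend on $k$ and on the point $x$ considered.

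**Step 1: subharmonic limits.** Let $\phi$ be a sequence of holomorphic functions on $D_9$ with $B^{-1}\log|\phi|$ locally bounded above. By [H, §3.2], along a subsequence one of two things happens. Either $B^{-1}\log|\phi|\to-\infty$ locally uniformly, and we call $\phi$ *degenerate*. Or it converges to a subharmonic function $[\phi]$ in $L^1_{\rm loc}$, together with its gradient.

In the second case, along a further subsequence, almost every $x$ satisfies
$$\frac{\log|\phi(x)|}{B}\to[\phi](x),\qquad \frac{\phi(x+\zeta/B)}{\phi(x)}\to \exp\big(2\partial[\phi](x)\,\zeta\big), \tag{3.2}$$
locally uniformly for $\zeta\in\mathbb C$. To see the second limit, note that $\phi'/(B\phi)\to2\partial[\phi]$ in $L^1_{\rm loc}$. So for each $L$,
$$\int_{|\zeta|<L}\Big|\frac{\phi'}{B\phi}(x+\zeta/B)-2\partial[\phi](x)\Big|\to0$$
in $L^1_{\rm loc}$ as a function of $x$. Also, $\phi$ has $O(B)$ zeros in each compact set, and the points within $L/B$ of them have area $O(1/B)$. Along a diagonal subsequence, for almost every $x$, the rescaled logarithmic derivative is therefore eventually holomorphic on each disc and converges locally uniformly. Integrating gives (3.2).

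From (3.2) and Cauchy's estimates, for nondegenerate sequences,
$$[W(\phi_1,\dots,\phi_m)]\le[\phi_1]+\dots+[\phi_m]\quad\text{a.e.} \tag{3.3}$$

Let $W_I$ be the Wronskian of the $a_j$ with $j\in I$, and $W_\emptyset=1$. We use the classical identity
$$W\big(W_{I\cup\{j_1\}},\dots,W_{I\cup\{j_m\}}\big)=\pm W_I^{\,m-1}\,W_{I\cup\{j_1,\dots,j_m\}}. \tag{3.4}$$
No $W_I$ is degenerate. Otherwise take a minimal degenerate set $I\cup\{j_1\}$, and let $j_2,\dots,j_m$ be all the remaining indices. The left side of (3.4) is then degenerate, whereas by (3.1) the right side is not. The same argument applies after any unitary transformation of $(a_1,\dots,a_k)$.

**Step 2: an energy estimate.** Let $(b_j)$ be a random unitary transform of $(a_j)$. The quantity
$$\log\Big(\sum_{|I|=m}|W_I|^2\Big)^{1/2}-\log|W(b_1,\dots,b_m)|$$
is nonnegative. Its expectation is a finite constant depending only on $k$ and $m$, because the unitary group is transitive on decomposable unit $m$-vectors. So for each $B$ we can choose the transform so that these $k$ quantities have integrals $O(1)$ over $D_9$. Then
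$$S_m:=[W(b_1,\dots,b_m)]=\max_{|I|=m}[W_I],$$
and $S_m$ also dominates the limit for the Wronskian of any $m$ of the $b_j$. Put $S_0=0$.

Apply (3.3) and (3.4) to the $b_j$, with $I=\{1,\dots,m-1\}$ and the two extra indices $m,m+1$. This gives $S_{m-1}+S_{m+1}\le2S_m$. Thus the functions $v_m=S_m-S_{m-1}$ satisfy
$$1\ge v_1\ge\dots\ge v_k,\qquad \sum_m v_m=[W]\quad\text{a.e.}$$
Mollifying the $S_m$ preserves these inequalities. For the mollified functions, summation by parts gives, with $e^{v_{k+1}}:=0$,
$$\Delta\sum_m e^{v_m}=\sum_m e^{v_m}|\nabla v_m|^2+\sum_m(e^{v_m}-e^{v_{m+1}})\Delta S_m\ \ge\ \sum_m e^{v_m}|\nabla v_m|^2 .$$
Integrate against a cutoff function and use Fatou's lemma. Together with (3.1), this gives
$$\int_{D_2}\sum_m\Big(1-v_m+e^{v_m}|\nabla v_m|^2\Big)\le Ck. \tag{3.5}$$

**Step 3: typical points.** Let $u=\lim U/B=\max(0,[a_1],\dots,[a_k])$. Then $0\le u\le1$ and $\Delta u(\overline{D_1})\ge c_0$. Testing $\Delta u$ and $\Delta(u^2)$ against cutoff functions gives $\int_{D_2}|\nabla u|\ge c$ and $\int_{D_2}|\nabla u|^2\le C$. Since $\nabla u=0$ a.e. on $\{u=0\}$, for a suitable $c>0$ the set
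$$E=\{x\in D_2:\ u(x)>0,\ |\nabla u(x)|\ge c\}$$
has area at least $c$.

Remove a null set from $E$ so that, at each $x\in E$, the preceding almost-everywhere statements hold for all our Wronskians. We may also assume that $\nabla[a_j](x)=\nabla u(x)$ whenever $[a_j](x)=u(x)$.

Relabel so that $[a_1]>0$ somewhere in $D_2$. As $[a_1]\le1$, this gives $\|[a_1]\|_{L^1(D_4)}\le C$. For $j\ge2$ put
$$y_j=[W(a_1,a_j)]-2[a_1].$$

Fix $x\in E$, put $\beta=2\partial u(x)$, and use the coordinate $\zeta$ given by $z=x+\zeta/(\beta B)$. Suppose that $[a_i](x)=u(x)$, as holds for at least one $i$. Then $a_i/a_i(x)\to e^\zeta$. So for large $B$, the image under $a_i$ of any fixed $\zeta$-disc of radius $4$ contains a circle centred at $0$. That disc therefore contains a point where $|g(a_i)|=M(|a_i|,g)$. Since $g(a_j)=g(a_i)$, at that point $|a_j|\ge|a_i|$ for all $j$.

By (3.2), it follows that $[a_j](x)=u(x)$ for all $j$. So the argument applies to every index $i$. Writing $\psi_j=\log(a_j/a_1)$, we obtain:

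> $(\ast)$ For each $j$, $a_j/a_j(x)\to e^\zeta$, and $\operatorname{Re}\psi_j$ has a zero in any fixed disc of radius $4$ once $B$ is large.

Now $d\psi_j/d\zeta=W(a_1,a_j)/(\beta Ba_1a_j)$. By (3.2), for $j\geq 2$,
$$|\psi_j'(0)|=e^{(y_j(x)+o(1))B},\qquad \frac{\psi_j'(\zeta)}{\psi_j'(0)}\to e^{\lambda\zeta},\qquad \lambda=\frac{2\partial y_j(x)}{\beta}. \tag{3.6}$$
Since $\psi_j'\to0$ by $(\ast)$, we have $y_j(x)\le0$.

By $(\ast)$ and (3.6), a subsequence of $\operatorname{Re}\psi_j/|\psi_j'(0)|$ converges to a harmonic function with a zero in every closed disc of radius $4$. If $\lambda=0$, this limit is affine and nonconstant, which is impossible. Otherwise it equals $\operatorname{Re}(\alpha e^{\lambda\zeta})+\text{const}$ with $\alpha\ne0$, and so has no zeros in some open strip of width $\pi/|\lambda|$. Hence $|\lambda|\ge\pi/8$. We have shown that
$$y_j\le0\quad\text{and}\quad|\nabla y_j|\ge c\qquad\text{on }E. \tag{3.7}$$

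**Step 4: choice of the point.** By (3.3) and (3.4) with $I=\{1\}$,
$$\sum_{j\ge2}[W(a_1,a_j)]\ge[W]+(k-2)[a_1].$$
Each summand is at most $2$, so the $L^1(D_4)$ norms of the summands add up to at most $Ck$. The standard interior estimates for subharmonic functions give
$$\sum_{j\ge2}\Big(\|\nabla y_j\|_{L^1(D_3)}+|\Delta y_j|(D_3)\Big)\le Ck.$$

Let $\chi$ be a cutoff function supported in $D_3$ and equal to $1$ on $D_2$. For smooth $y$, let $y^\delta$ be its truncation at $\pm\delta$. Integration by parts gives
$$\int_{\{|y|<\delta\}}\chi|\nabla y|^2=\int\chi\,\nabla y^\delta\cdot\nabla y\le\delta\int\big(|\nabla\chi||\nabla y|+\chi|\Delta y|\big).$$
Apply this to mollifications of the $y_j$, and use Fatou's lemma and (3.7). For every $\delta>0$ we obtain
$$\sum_{j\ge2}\operatorname{area}\{x\in E: y_j(x)>-\delta\}\le C\delta k.$$

Put $\lambda_m=\partial v_m(x)/\partial u(x)$. Combining the last estimate with (3.5), we find $x\in E$ such that
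$$\frac1\delta\,\#\{j\ge2:y_j(x)>-\delta\}+\sum_m\Big(1-v_m(x)+e^{v_m(x)}|\lambda_m|^2\Big)\le Ak, \tag{3.8}$$
where $A$ is a positive integer independent of $\delta$ and $k$. Take $\delta=1/(4A)$ and fix such an $x$. The set $\mathcal J=\{1\}\cup\{j\ge 2:y_j(x)\le-\delta\}$ has at least $3k/4$ elements.

**Step 5: the limiting differential equation.** Let $V=\operatorname{span}(a_1,\dots,a_k)$ and $D=d/d\zeta$. Then $V$ is the kernel of the operator
$$(D-P_k)\cdots(D-P_1),\qquad P_m=D\log\frac{W(b_1,\dots,b_m)}{W(b_1,\dots,b_{m-1})}.$$
By (3.2), $P_m\to\lambda_m$ locally uniformly.

Give $V$ the Hilbert norm $\|\phi\|^2=\sum_{i<k}|D^i\phi(0)|^2$. By continuous dependence for linear differential equations, every bounded sequence $\phi\in V$ has a subsequence converging locally uniformly on $\mathbb C$ to a solution of
$$(D-\lambda_k)\cdots(D-\lambda_1)\phi=0. \tag{3.9}$$
In particular, each fixed derivative of $\phi\in V$ is $O(\|\phi\|)$ on each fixed disc.

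Let $p$ be the dimension of the space of $2\pi i$-periodic solutions of (3.9). It is the number of distinct integers among the $\lambda_m$. By (3.8), at most $2Ak/\log k$ indices have $v_m(x)<-\frac12\log k$. At most $A\sqrt k$ of the others have $|\lambda_m|>\sqrt k$. Hence
$$p\le \frac{2Ak}{\log k}+A\sqrt k+2\sqrt k+1\le \frac{Ck}{\log k}. \tag{3.10}$$

**Step 6: many solutions are periodic.** We show that $k\le Cp$. With (3.10), this proves the proposition.

Put $R=a_1(x)$ and replace the coordinate $\zeta$ by $\log(a_1/R)$. This change of coordinate fixes $0$ and tends to the identity locally uniformly. So the compactness property of $V$ is unaffected. Put
$$\eta=e^{-\delta B/2},\qquad K=40A^2,\qquad G(\zeta)=g(Re^\zeta),\qquad \Psi_j=\zeta+\psi_j .$$
Then $\eta^K=e^{-5AB}$ and $G\circ\Psi_j=G$.

For $j\in\mathcal J$, (3.6) gives $\Psi_j'=1+o(\eta)$ on every fixed disc. So the equation
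$$\Psi_j(\kappa_j(\zeta))=\Psi_j(\zeta+2\pi i)-2\pi i$$
defines a holomorphic map $\kappa_j=\mathrm{id}+o(\eta)$ on $D_1$. Since $G$ is $2\pi i$-periodic, $G\circ\kappa_j=G$. Thus $\kappa_j\in\mathcal S(1,\eta)$, and the function $\hat a_j=a_j/R=e^{\Psi_j}$ satisfies
$$\hat a_j(\zeta+2\pi i)=\hat a_j(\kappa_j(\zeta)).$$

By Lemma 5 there are $d$ and $r$, depending only on $K$, such that on $D_r$,
$$\kappa_j-\mathrm{id}=\sum_{\nu=1}^d t_{j\nu}X_\nu+O(\eta^{K+1}),\qquad |t_{j\nu}|\le1,\quad X_\nu=O(\eta).$$
To get this normalisation, choose among the approximating functions a basis of their span with maximal volume, and use Cramer's rule. Add zero terms if the basis has fewer than $d$ elements.

For $\xi\in\mathbb C^{\mathcal J}$ put $\phi_\xi=\sum_j\xi_j\hat a_j$. For a multi-index $\alpha$, let $t^\alpha\xi$ be the vector with entries $\xi_j\prod_\nu t_{j\nu}^{\alpha_\nu}$. Taylor's formula gives, on $D_r$,
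$$\phi_\xi(\zeta+2\pi i)-\phi_\xi(\zeta)=\sum_{1\le|\alpha|\le K}\frac{X^\alpha}{\alpha!}\,D^{|\alpha|}\phi_{t^\alpha\xi}+O(\eta^{K+1}|\xi|). \tag{3.11}$$
The number $d'$ of terms in the sum depends only on $K$.

Let $n(s)$ be the number of singular values of $\xi\mapsto\phi_\xi$ that are at least $\eta^s$. We may assume that $n(s)$ is independent of $B$ for $s=-\frac12,0,\frac12,\dots,K$. By $(\ast)$ we have $\|\hat a_j\|=O(1)$ for all $j$, so $n(-\frac12)=0$.

The corresponding map on all of $\mathbb C^k$ has determinant of modulus
$$\exp\big(([W](x)-ku(x)+o(1))B\big)\ge\exp\big(-(Ak+o(1))B\big),$$
by (3.8). Its singular values are $O(1)$, so at most $k/4$ of them are smaller than $e^{-5AB}$. The subspace $\mathbb C^{\mathcal J}$ has codimension at most $k/4$. The min–max principle therefore gives $n(K)\ge k/2$.

Fix $s\in\{-\frac12,0,\dots,K-\frac12\}$. There are subspaces $Z,Q$ of $\mathbb C^{\mathcal J}$ with the following properties:

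* $Z$ has codimension $n(s)$, and $\|\phi_\xi\|\le\eta^s|\xi|$ on $Z$;
* $Q$ has dimension $n(s+\frac12)$, and $\|\phi_\xi\|\ge\eta^{s+1/2}|\xi|$ on $Q$.

Let $Q'$ consist of those $\xi\in Q$ with $t^\alpha\xi\in Z$ for all $1\le|\alpha|\le K$. Then $\dim Q'\ge n(s+\frac12)-d'n(s)$. For $\xi\in Q'$, the right side of (3.11) is
$$O(\eta^{s+1}|\xi|)=O(\eta^{1/2}\|\phi_\xi\|).$$
So, along a subsequence, an orthonormal basis of $\{\phi_\xi:\xi\in Q'\}$ converges to linearly independent $2\pi i$-periodic solutions of (3.9). Hence
$$n(s+\tfrac12)\le d'n(s)+p.$$
Applying this $2K+1$ times gives $k/2\le n(K)\le Cp$. $\square$

## 4. Proof of Theorem 3

We find discs on which Proposition 6 applies with an absolute $c_0$. In this section $C$ is absolute.

Write $z=e^s$, and regard the $a_j$ and $U$ as functions on the half-cylinder $\{\operatorname{Re}s<0\}/2\pi i\mathbb Z$. Let $W\not\equiv0$ be the Wronskian with respect to $s$. Let $T(t)$ be the mean of $U$ over $\operatorname{Re}s=t$. It is convex and nondecreasing. The growth hypothesis and the Poisson inequality give $\limsup_{t\to0^-}t^2T(t)=\infty$.

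For large $i$, define $t_i$ by $T(t_i)=3^i$, and put $\ell_i=t_{i+1}-t_i$. Convexity gives $\ell_{i+1}\le3\ell_i$. The sequence $2^i\ell_i$ is unbounded, since otherwise $t_i=O(2^{-i})$ and $t^2T(t)\to0$. So for infinitely many $i$ we have $2^{i+1}\ell_{i+1}\ge\max(1,2^i\ell_i)$.

For such $i$ write $t=t_i$, $\ell=\ell_i$ and $T=3^i$. Then
$$T(t+\ell)=3T,\qquad T(t+\tfrac32\ell)\le9T,\qquad\log(1/\ell)=o(T).$$

Let $\Sigma_\theta=\{|\operatorname{Re}s-t|<\theta\ell\}$. Since $T(t+\ell)-2T(t)+T(t-\ell)\ge T$, Jensen's formula gives
$$\Delta U(\Sigma_1)\ge T/\ell. \tag{4.1}$$
Also $\int_{\Sigma_{3/2}}U\le C\ell T$. For $s\in\Sigma_{1.1}$, Cauchy's estimates and the sub-mean value inequality give
$$\log^+|W(s)|\le Ck\ell^{-2}\int_{|s'-s|<\ell/5}U+O(\log(1/\ell)).$$
As $W$ is holomorphic in $z\in D_1$, the circular means of $\log|W|$ are bounded below near $|z|=1$. Hence, for large $i$,
$$\int_{\Sigma_{1.1}}\Big(U+\frac1k\big|\log|W|\big|\Big)\le C\ell T. \tag{4.2}$$

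Put $r=\ell/100$. Cover $\Sigma_1$ by at most $C/\ell$ discs $D(s_\nu,r)$ with centres in $\Sigma_1$, so that the discs $D(s_\nu,10r)$ have bounded overlap. Set
$$B_\nu=T+r^{-2}\int_{D(s_\nu,10r)}\Big(U+\frac1k\big|\log|W|\big|\Big).$$
By (4.2), $\sum_\nu B_\nu\le CT/\ell$. By (4.1), some $\nu$ has $\Delta U(D(s_\nu,r))\ge c_0B_\nu$, with $c_0$ absolute.

For large $i$, the functions $x\mapsto a_j(s_\nu+rx)$ satisfy (3.1) with $B=B_\nu$. The bound $U\le B$ on $D_9$ is the sub-mean value inequality. The rescaling changes $\log|W|$ by $O(\log(1/r))=o(B)$. Since $B\ge3^i\to\infty$, Proposition 6 applies. $\square$

## 5. Proof of Theorem 2(a)

### Growth estimates

Pólya's inequality [P] gives an absolute $c>0$ such that entire functions $\phi,\psi$ satisfy
$$M(2r,\phi\circ\psi)\ge M\big(cM(r,\psi)-2|\psi(0)|,\ \phi\big) \tag{5.1}$$
whenever the radius on the right is positive. Since $f$ is transcendental, $\mu(2r)/\mu(r)\to\infty$ and $\log\mu(r)/\log r\to\infty$.

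Fix a large $R$. For $t\ge R$ and $n\ge1$,
$$M(4t,f^n)\ge\mu^n(t),\qquad M(8\mu(t),\,g\circ f^n)\ge M(\mu^n(t),g). \tag{5.2}$$
The first inequality follows by induction from (5.1) with $\psi=f$. The second follows from the first and (5.1) with $\psi=f^n$, since $|f^n(0)|\le\mu^n(t)$. Neither uses (1.1).

Using (1.1) and $g\circ f^n=h^n\circ g$, we obtain, for $t\geq R$ and all $n$,
$$M(\mu^{l+2}(t),h^n)\ge M(\mu^n(t),g). \tag{5.3}$$

Say that an entire function $\phi$ has *property (P)* if, for every $C$, all components of $\{|\phi|<C\}$ are bounded. This property is preserved by composition.

### Case 1: $f$ or $g$ fails (P)

That function has bounded minimum modulus, so its lower order is at least $1/2$ [Kj]. By (1.1), after increasing $l$ we may assume that $\mu^l(r)\ge e^r$ for large $r$.

Put $n=7l+4$. Let $\sigma_1,\dots,\sigma_k$ be inverse germs of $g$ at $q$ such that the $f^n\circ\sigma_j$ are linearly independent. We show that $k\le k_0$. Constants $C$ may now depend on these germs.

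Let $X$ be the unramified Riemann surface, spread over the $w$-plane, obtained by continuing $(\sigma_1,\dots,\sigma_k)$ simultaneously. The functions $a_j=f^n\circ\sigma_j$ are holomorphic on $X$ and satisfy $g(a_j)=h^n(w)$. It suffices to find a holomorphic map $D_1\to X$ under which $a_1$ pulls back to a function with the growth required in Theorem 3.

If $X$ is not hyperbolic, compose a covering $\mathbb C\to X$ with $z\mapsto\exp((1-z)^{-4})$. The latter map takes every large value $v$ at a point with $1-|z|\sim(\log|v|)^{-1/4}$. This gives the required growth, because a nonconstant entire function has at least linear maximum modulus.

Suppose now that $X$ is hyperbolic. For large $t$, let $\alpha:[0,L]\to\mathbb C$ be the unit-speed path which runs along the real axis from $0$ to $2\mu^{l+2}(t)$ and then once round the circle of that radius about $0$. Thus $L\le20\mu^{l+2}(t)$.

Fix a small disc $D$ about $q$ with all $\sigma_j$ holomorphic near $\overline D$. For $\xi\in D$, let $z_j(s,\xi)$ be the continuation of $\sigma_j$ along $\xi+\alpha(s)$, as far as it exists. For fixed $s$, the map $\xi\mapsto z_j(s,\xi)$ is injective and holomorphic where defined, with derivative $1/g'(z_j)$. So for any weight $\omega\ge0$,
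$$\int_D\sum_j\int\frac{\omega(z_j)}{|g'(z_j)|^2}\,ds\,dA(\xi)\le kL\int_{\mathbb C}\omega . \tag{5.4}$$

First take the integrable weight $\omega(z)=\big((e+|z|)\log(e+|z|)\big)^{-2}$. Since $|\partial_sz_j|=1/|g'(z_j)|$, Chebyshev's inequality and Cauchy–Schwarz show that, for $\xi$ in a set of at least two thirds of the area of $D$,
$$|z_j(s,\xi)|<r:=\exp\exp(CL)$$
for all $j$, wherever $z_j$ is defined. For almost every $\xi$, the path $\xi+\alpha$ avoids the countably many critical values of $g$. A bounded inverse branch then continues along the whole path.

Next take $\omega$ to be the indicator function of $D_r$ in (5.4). We obtain a point $\xi$ for which all the continuations exist on $[0,L]$, stay in $D_r$, and satisfy
$$\sum_j\int_0^L|g'(z_j)|^{-2}\,ds\le CLr^2.$$

By Landau's lemma, the local inverse of $g$ at a noncritical point $z\in D_r$ is holomorphic on a disc about $g(z)$ of radius $c|g'(z)|^2/M(r+1,g)$, with $c$ absolute. By the Schwarz lemma, the lift of $\xi+\alpha$ to $X$ has hyperbolic length at most $CLr^2M(r+1,g)$.

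For large $t$ we have $r+1\le\mu^{3l+3}(t)$, and so $M(r+1,g)\le\mu^{4l+3}(t)$. The lifted path therefore lies within distance $\rho:=\mu^{4l+4}(t)$ of the base point of $X$.

The circular part of $\xi+\alpha$ surrounds $D_{\mu^{l+2}(t)}$. By (5.3), it contains a point $w$ with $|h^n(w)|\ge M(\mu^n(t),g)$. Since $g(a_1)=h^n(w)$, at the corresponding point of $X$ we have
$$|a_1|\ge\mu^n(t)=\mu^{3l}(\rho)\ge\exp\exp\exp\rho .$$
Take a universal covering $D_1\to X$ sending $0$ to the base point. The point just found has a preimage $z$ with $1-|z|\ge e^{-\rho}$. Letting $t\to\infty$ gives the required growth.

### Case 2: $f$ and $g$ both have (P)

We use the following consequence of the theorems of Engstrom and Ritt [ZM, Lemma 2.8 and Theorem 2.17].

> Suppose that nonconstant polynomials satisfy $P_1\circ Q_1=P_2\circ Q_2$, and that $Q_1,Q_2$ have no common right compositional factor of degree greater than $1$. Then, up to affine maps, one of $Q_1,Q_2$ is a power or a Chebyshev polynomial. In particular, it has at most two finite critical values.

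Put $n=l+3$. The map $(g,f^n)$ takes values in the analytic curve $\{(x,y):h^n(x)=g(y)\}$. It lifts to a map $\psi:\mathbb C\to Y$, where $Y$ is the normalisation of an irreducible component. Thus
$$g=g_1\circ\psi,\qquad f^n=f_1\circ\psi,$$
where $(g_1,f_1)$ is injective on $Y$ outside a discrete set.

The surface $Y$ is noncompact and not hyperbolic, so it is $\mathbb C$ or $\mathbb C^*$. If $Y=\mathbb C^*$, then $g$ is bounded on a level curve of the harmonic function $\log|\psi|$. Such a curve is unbounded, contrary to (P). So $Y=\mathbb C$.

Both $g_1$ and $f_1$ have (P). Indeed, let $S$ be a component of $\{|g_1|<C\}$. Any component of $\psi^{-1}(S)$ is bounded, because $g$ has (P). So $\psi$ maps it properly onto $S$, and $S$ is bounded. The same argument applies to $f_1$. Consequently
$$H:=h^n\circ g_1=g\circ f_1$$
has (P).

Let $D$ be a large disc about $0$ whose boundary contains no critical value of $H$. Let $\Omega$ be the component of $H^{-1}(D)$ containing $0$. Then $\Omega$, $g_1(\Omega)$, $f_1(\Omega)$ and $D$ are Jordan domains. They form a commutative square of proper maps, which are coverings on the boundary circles.

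Cone off the four boundary circles. This gives a commutative square of branched coverings of spheres, unbranched in the added discs except at the cone points. Identify the sphere containing $D$ with $\widehat{\mathbb C}$, pull back its complex structure, and uniformise with the cone points at infinity.

We obtain a polynomial identity $P_1\circ Q_1=P_2\circ Q_2$, in which $Q_1,Q_2$ correspond to $g_1|_\Omega$ and $f_1|_\Omega$. They have no common right factor of degree greater than $1$, because $(g_1,f_1)$ is generically injective. Hence $g_1|_\Omega$ or $f_1|_\Omega$ has at most two critical values.

As $D$ grows, $\Omega$ exhausts $\mathbb C$. So $g_1$ or $f_1$ has at most two critical values. By (P) this function has no finite asymptotic values, so it is a covering over the exterior of a large disc. If it were transcendental, the preimage of a large circle would contain an unbounded curve, contrary to (P). Hence it is a polynomial.

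If $f_1$ were a polynomial, then (5.1) and (1.1) would give
$$\log M(r,f^n)=O(\log M(r,\psi))=O(\log M(2r,g))=O(\log\mu^{l+1}(r)).$$
But (5.2) gives $M(r,f^n)\ge\mu^{l+2}(r)$ for large $r$, a contradiction. So $g_1$ is a polynomial.

For each inverse germ $\sigma$ of $g$ at $q$, the germ $\psi\circ\sigma$ is one of the finitely many inverse germs of $g_1$. Hence there are only finitely many germs $f^n\circ\sigma=f_1\circ\psi\circ\sigma$. $\square$

## 6. Proof of Theorem 2(b)

The fast escaping set $A(f)$ consists of the points $z$ for which there is $L$ with $|f^{m+L}(z)|\ge\mu^m(R)$ for all $m$. It does not depend on the large number $R$. Its boundary is $J(f)$, and it contains every Fatou component that it meets [BH, RS].

We also have $g^{-1}(A(h))\subset A(f)$ [BH]. In our setting this follows from (5.3): if $g(z)\in A(h)$, then for some $L$ and all $m$,
$$|g(f^{m+L}(z))|=|h^{m+L}(g(z))|\ge M(\mu^{l+2}(R),h^m)\ge M(\mu^m(R),g).$$

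Suppose that $\Omega$ is a Fatou component of $f$ such that $g(\Omega)$ meets $J(h)$. The open set $g(\Omega)$ meets $A(h)$, so $\Omega\subset A(f)$. Repelling periodic points are dense in the perfect set $J(h)$. So we can choose $z_0\in\Omega$ such that $g'(z_0)\ne0$ and $q=g(z_0)$ is a repelling periodic point of $h$.

Replace $f$ and $h$ by iterates so that $q$ is fixed. This preserves (1.1). The points $z_m=f^m(z_0)$ escape fast, so
$$\frac{\log\log|z_m|}{m}\to\infty. \tag{6.1}$$
We shall contradict this.

**A finite-dimensional space.** Let $\mathcal A$ be the set of holomorphic germs $\sigma$ at $q$ with $g\circ\sigma=\mathrm{id}$. Using the branch of $h^{-1}$ fixing $q$, define
$$T\sigma=f\circ\sigma\circ h^{-1}.$$
Then $T$ maps $\mathcal A$ into itself. The spans of the sets $T^m\mathcal A$ decrease with $m$, and by part (a) they are eventually finite-dimensional. So there is $N$ such that, for all $m\ge N$, they equal one finite-dimensional space $V$.

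Let $\sigma_0\in\mathcal A$ be the germ with $\sigma_0(q)=z_0$, and put $\sigma_m=T^m\sigma_0$. Then $\sigma_m(q)=z_m$.

**A Riemann surface.** Choose a basis $\rho_1,\dots,\rho_d$ of $V$ from $T^N\mathcal A$. The germ $(\rho_1,\dots,\rho_d)$ parametrises a smooth branch of the analytic curve
$$\{x\in\mathbb C^d:g(x_1)=\dots=g(x_d)\}.$$
Let $Y$ be the normalisation of the irreducible component containing this branch, and let $y_0\in Y$ correspond to $q$.

The function $\pi=g\circ\rho_1$ is a local coordinate at $y_0$. We use it to identify germs at $q$ with germs at $y_0$. Every element of $V$ is then holomorphic on $Y$, and $g\circ\sigma=\pi$ on $Y$ for all $\sigma\in T^N\mathcal A$.

We use the following extension principle.

> Let $\phi$ be a nonconstant germ of a holomorphic map from $Y$ to $Y$. If $v\circ\phi$ extends holomorphically to $Y$ for every $v\in V$, then $\phi$ extends to a holomorphic self-map of $Y$.

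Indeed, by the identity theorem the extensions of the $\rho_i\circ\phi$ map $Y$ into the chosen component. This nonconstant map lifts uniquely to the normalisation.

Let $F$ be the germ at $y_0$ corresponding to $h$. For $\sigma\in T^N\mathcal A$,
$$(T\sigma)\circ F=f\circ\sigma. \tag{6.2}$$
These germs $T\sigma$ span $V$. So $F$ extends to a self-map of $Y$, and both (6.2) and $\pi\circ F=h\circ\pi$ hold on $Y$.

The map $F$ has the repelling fixed point $y_0$, so $Y$ is not hyperbolic. It is not compact either. Thus $Y$ is $\mathbb C$ or $\mathbb C^*$.

**Automorphisms.** By Nevanlinna's theorem on totally ramified values, all but finitely many complex numbers have a simple preimage under $\sigma_N:Y\to\mathbb C$. Since $z_m\to\infty$, this includes $z_{N'}$ for some $N'>N$. So there is a germ $\gamma:(Y,y_0)\to Y$ with $\sigma_N\circ\gamma=\sigma_{N'}$. Composing with $g$ gives $\pi\circ\gamma=\pi$.

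For $m\ge N$, define the germ
$$\gamma_m=F^m\circ\gamma\circ F^{-m}$$
at $y_0$, using the branch of $F^{-m}$ fixing $y_0$. It satisfies $\pi\circ\gamma_m=\pi$, so it is locally invertible.

If $\sigma\in T^N\mathcal A$, then $\sigma\circ\gamma\in\mathcal A$. By (6.2),
$$(T^m\sigma)\circ\gamma_m=T^m(\sigma\circ\gamma)\in V.$$
These germs $T^m\sigma$ span $V$. Hence $v\mapsto v\circ\gamma_m$ maps $V$ injectively into itself, and so bijectively.

The extension principle now applies to $\gamma_m$ and to its local inverse. Thus $\gamma_m$ is an automorphism of $Y$ preserving $\pi$ and $V$. Moreover,
$$F\circ\gamma_m=\gamma_{m+1}\circ F,\qquad \sigma_{N'+m}=\sigma_{N+m}\circ\gamma_m. \tag{6.3}$$

**The contradiction.** Let $\Gamma$ be the group generated by the $\gamma_m$ with $m\ge N$. A group of automorphisms of $\mathbb C$ or $\mathbb C^*$ preserving a nonconstant holomorphic function is either finite, or has an infinite cyclic subgroup of translations of index at most two. So $\Gamma$ is finitely generated.

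By (6.3), each $\theta\in\Gamma$ satisfies $F\circ\theta=\varphi(\theta)\circ F$ for some $\varphi(\theta)\in\Gamma$. This element is unique because $F$ is nonconstant. Thus $\varphi$ is an endomorphism of $\Gamma$ with $\varphi(\gamma_m)=\gamma_{m+1}$.

An endomorphism multiplies word length by at most a constant $C>1$. So $\gamma_m$ has word length $O(C^m)$, and its operator norm on $V$ is at most $\exp(O(C^m))$. By (6.3),
$$\log\|\sigma_{N'+m}\|\le\log\|\sigma_{N+m}\|+O(C^m).$$
Hence $\log^+\|\sigma_m\|=O(C^m)$. Since $z_m=\sigma_m(y_0)$, we get $\log^+|z_m|=O(C^m)$. This contradicts (6.1). $\square$

## 7. Proof of Theorem 1

We first show that (1.1) is automatic when $h-f$ is constant. For $h=f$ this goes back to Baker [B1].

For $r\ge R$, with $R$ large, we have $2M(r,h)\le\mu(2r)$. By induction, $2M(r,h^n)\le\mu^n(2r)$. Put $r_0=\max(R,M(8\mu(R),g))$, and choose $l$ with $2r_0\le\mu^{l-1}(R)$. By (5.2),
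$$M(\mu^n(R),g)\le M(8\mu(R),h^n\circ g)\le M(r_0,h^n)\le\mu^{n+l-1}(R).$$
For $\mu^{n-1}(R)\le r\le\mu^n(R)$ this gives $M(r,g)\le\mu^l(r)$, as required.

**Entire functions.** Theorem 2 with $h=f$ gives $g(\mathcal F(f))\subset\mathcal F(f)$. So on $\mathcal F(f)$ the iterates of $g$ omit the infinite set $J(f)$. By Montel's theorem, $\mathcal F(f)\subset\mathcal F(g)$. Equality follows by symmetry.

**Self-maps of $\mathbb C^*$.** Let $\tilde f,\tilde g$ be lifts of $f,g$ under the exponential map. They are transcendental entire functions, and
$$\tilde g\circ\tilde f=(\tilde f+2\pi im)\circ\tilde g$$
for some integer $m$.

By Bergweiler's theorem [Be], every lift of $f$ has Fatou set $\exp^{-1}(\mathcal F(f))$. This applies to both $\tilde f$ and $\tilde f+2\pi im$. Theorem 2 therefore gives $g(\mathcal F(f))\subset\mathcal F(f)$, and we conclude as before.

**Functions with poles.** If neither function lies in $\mathcal P$, the conclusion is the theorem of Tsantaris [T] quoted in the introduction.

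Suppose that $f\in\mathcal P$, and translate its pole to $0$. Then $0$ is also the only pole of $g$. If $g(z)=0$, then $f(g(z))=\infty$, whereas $g(f(z))$ is finite because $f(z)\in\mathbb C^*$. So $g$ omits $0$ as well.

Thus $f$ and $g$ restrict to commuting self-maps of $\mathbb C^*$, and their Julia sets agree there. The points $0$ and $\infty$ belong to both Julia sets. $\square$
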